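\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\KC}{K_{\C}}
\newcommand{\p}{\partial}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\M}{\textup{(M)}}

\title[Characterization of nonpositive complex sectional curvature]{Energy of harmonic maps and a metric characterization of nonpositive complex sectional curvature}
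\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a Riemannian manifold. The Siu--Sampson theorem on harmonic maps from K\"ahler manifolds to $N$, and Toledo's theorem on the energy over Teichm\"uller space, both assume that $N$ has nonpositive complex sectional curvature, $\KC\le0$. This hypothesis is an algebraic condition on the curvature tensor.

We express it in terms of the distance function alone, which settles the case $\KC\le0$ of Gromov's problem on the geometric meaning of curvature conditions. A Hadamard manifold has $\KC\le0$ if and only if the least energy of maps from a K\"ahler ball, with given boundary values, is monotone in the K\"ahler potential. It is also equivalent that the least energy of an annulus spanning two loops be subharmonic in the complex modulus.

We give three applications. First, the monotonicity property passes to ultralimits, and every bound $\KC\le\kappa$ passes to $C^0$ limits of metrics. Second, the theorems of Siu--Sampson and Toledo hold for all complete $\CAT$ spaces with this property. Third, we prove the converse of Toledo's theorem for closed negatively curved manifolds.
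\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $N$ be a Riemannian manifold, and extend its metric and curvature tensor complex multilinearly. For $Z,W\in T_pN\otimes\C$ put
\[
\K(Z,W):=\langle R(Z,W)\overline W,\overline Z\rangle,
\qquad
|Z\wedge W|^2:=|Z|^2|W|^2-|\langle Z,\overline W\rangle|^2 .
\]
One writes $\KC\le\kappa$ if $\K(Z,W)\le\kappa|Z\wedge W|^2$ for all $Z,W$. The condition $\KC\le0$ is called {\it nonpositive complex}, or {\it Hermitian}, {\it sectional curvature}. It implies nonpositive sectional curvature, and it is strictly stronger in dimension at least four.

Two theorems account for its importance. If $\KC\le0$, then harmonic maps from compact K\"ahler manifolds to $N$ are pluriharmonic, by Siu \cite{Siu} and Sampson \cite{Sam}. Under the same hypothesis, Toledo \cite{Tol} proved that the energy of harmonic maps from a closed surface to $N$ is plurisubharmonic on Teichm\"uller space. Both proofs use a Bochner formula, so they need a smooth target.

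\medskip
For sectional curvature, triangle comparison gives a formulation that involves no derivatives of the metric. The problem of finding such a geometric meaning for the other sign conditions on curvature goes back to Gromov \cite{Gro91}. For $\KC\le0$ we make it precise as follows.

\begin{question}\label{q_metric}
Is there a property of metric spaces that is equivalent to $\KC\le0$ for Hadamard manifolds, passes to limits, and implies the Siu--Sampson theorem?
\end{question}

One can also ask whether the hypothesis is merely a feature of the Bochner method.

\begin{question}\label{q_converse}
Which negatively curved manifolds satisfy the conclusion of Toledo's theorem?
\end{question}

Sections~\ref{intro1}--\ref{intro3} answer the three parts of Question~\ref{q_metric} affirmatively. Section~\ref{intro4} answers Question~\ref{q_converse} for closed manifolds.

\subsection{Monotonicity in the K\"ahler potential}\label{intro1}
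Let $Y$ be a complete $\CAT$ space and let $u$ be a locally Lipschitz map from a complex $n$-manifold to $Y$. In a chart, the limit
\[
h_u(\xi,\xi)=\lim_{s\to0}s^{-2}\,d\bigl(u(x+s\xi),u(x)\bigr)^2
\]
exists for almost every $x$ and is a quadratic form in $\xi$ \cite{Kir,KS}. Its $(1,1)$-part
\[
T_u:=i\sum_{j,k}h_u(\p_j,\p_{\bar k})\,dz_j\wedge d\bar z_k
\]
will be called the {\it energy form} of $u$. If $\Omega=\omega_1\wedge\dots\wedge\omega_{n-1}$ is a product of K\"ahler forms, we set
\[
E_\Omega(u):=\int T_u\wedge\Omega .
\]
When all the $\omega_j$ are equal, this is a constant multiple of the usual energy. Let $\B\subset\C^n$ be the closed unit ball. For a Lipschitz map $\alpha:\B\to Y$, let $\E_\Omega(\alpha)$ be the infimum of $E_\Omega$ over the Lipschitz maps $\B\to Y$ that agree with $\alpha$ on $\p\B$.

\begin{definition}\label{def_M}
The space $Y$ has {\it property} \M\ if the following holds for all $n\ge2$. Let $\omega$ be a K\"ahler form on $\B$, let $\gamma$ be a product of $n-2$ K\"ahler forms, and let $\psi\ge0$ be a smooth function, compactly supported in the interior, with $\omega+dd^c\psi>0$. Then every Lipschitz map $\alpha:\B\to Y$ satisfies
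\begin{equation}\label{eq_M}
\E_{\omega\wedge\gamma}(\alpha)\ \le\ \E_{(\omega+dd^c\psi)\wedge\gamma}(\alpha).
\end{equation}
\end{definition}

For $n=2$ this says that {\it raising the K\"ahler potential does not lower the least energy}.

There is also a test that uses only surfaces. Given smooth loops $\alpha_1,\alpha_2:S^1\to N$ and $0<|t|<1$, let $\mathcal A(t)$ be the least energy of a map
\[
f:\{|t|\le|z|\le1\}\to N,\qquad f(z)=\alpha_1(z)\ \text{ if }|z|=1,\qquad f(z)=\alpha_2(t/z)\ \text{ if }|z|=|t|.
\]

\begin{thm}\label{thm_char}
For a Hadamard manifold $N$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\KC\le0$;
\item[(b)] $N$ has property \M;
\item[(c)] inequality \eqref{eq_M} holds for $n=2$;
\item[(d)] for all smooth loops $\alpha_1,\alpha_2$, the function $\mathcal A$ is subharmonic on the punctured disc.
\end{enumerate}
\end{thm}

\subsection{Limits of spaces and of metrics}\label{intro2}
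By the {\it smooth part} of $Y$ we mean the largest open subset that is locally isometric to a smooth Riemannian manifold.

\begin{thm}\label{thm_limit}
Property \M\ is preserved by rescaling, finite products, passage to closed convex subsets, and ultralimits. If $Y$ has property \M, then $\KC\le0$ on its smooth part.
\end{thm}

In particular, if Hadamard manifolds with $\KC\le0$ converge in the pointed Gromov--Hausdorff sense to a smooth manifold, then the limit has $\KC\le0$. A local version of the argument treats every upper bound, without completeness.

\begin{thm}\label{thm_C0}
Let $\kappa\in\R$, and let $g_k$ be smooth Riemannian metrics on a manifold that converge locally uniformly to a smooth metric $g$. If $\KC\le\kappa$ for every $g_k$, then $\KC\le\kappa$ for $g$.
\end{thm}

\subsection{Harmonic maps to singular spaces}\label{intro3}
An equivariant map to $Y$ is called {\it harmonic} if it minimizes the energy among equivariant maps. Such a map is locally Lipschitz \cite{KS}. It is {\it pluriharmonic} if its restriction to every germ of a smooth complex curve is locally energy minimizing.

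\begin{thm}\label{thm_SS}
Let $Y$ be a complete $\CAT$ space with property \M.
\begin{enumerate}
\item Let $X$ be a compact K\"ahler manifold and let $\pi_1(X)$ act isometrically on $Y$. Then the infimum of the energy of equivariant maps $\widetilde X\to Y$ depends only on the K\"ahler class, and every equivariant harmonic map is pluriharmonic.
\item Let $\Sigma$ be a closed oriented surface of genus at least two and let $\pi_1(\Sigma)$ act isometrically on $Y$. Then the infimum of the energy of equivariant maps $\widetilde\Sigma\to Y$ is a plurisubharmonic function on Teichm\"uller space.
\end{enumerate}
\end{thm}

The reason for (1) is simple. On a compact manifold the least energy is monotone in the potential and is unchanged when a constant is added to it. Hence it does not depend on the potential at all. No bound on the dimension of $Y$ and no information on the singular set of the map is needed. For instance, the theorem applies to all ultralimits of symmetric spaces of noncompact type, even if their ranks tend to infinity; see Example~\ref{ex}.

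\subsection{The converse of Toledo's theorem}\label{intro4}
Closed surfaces already detect the curvature condition at every point of a closed manifold.

\begin{thm}\label{thm_converse}
Let $N$ be a closed manifold of negative sectional curvature. Then $\KC\le0$ if and only if, for every homotopy class of maps from a closed oriented surface of genus at least two to $N$, the least energy is plurisubharmonic on Teichm\"uller space.
\end{thm}

Sectional curvature in $[-4,-1]$ implies $\KC\le0$, by Hern\'andez \cite{Her} and Yau--Zheng \cite{YZ}. This pinching is therefore sufficient for Toledo's theorem, and it turns out to be optimal.

\begin{corollary}\label{cor_pinch}
For every $\varepsilon>0$ there are a closed $4$-manifold with sectional curvature in $[-4-\varepsilon,-1]$ and a homotopy class of surface maps into it whose least energy is not plurisubharmonic.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor_pinch} via Theorem~\ref{thm_converse}]
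A closed complex hyperbolic surface has sectional curvature in $[-4,-1]$, and $\K(Z,W)=0$ for independent vectors $Z,W$ of type $(1,0)$ at a point $p$. A $C^2$-small change of the metric adds a small positive multiple of the curvature tensor of the sphere at $p$. Then $\K(Z,W)>0$. Rescale the metric and apply Theorem~\ref{thm_converse}.
\end{proof}

\subsection{Earlier work and plan of the paper}
The Bochner formula that we use is that of Siu and Sampson, and the implication (a)$\Rightarrow$(d) is Toledo's theorem with a Dirichlet condition. Kim--Wan--Zhang \cite{KWZ} strengthened Toledo's inequality, Huang \cite{Hua} treated higher-dimensional domains, and To\v si\'c \cite{Tos} studied the case of equality. These results all take $\KC\le0$, or more, as a hypothesis. We know of no earlier converse or metric characterization.

For singular targets, pluriharmonicity was proved by Gromov--Schoen \cite{GS} for locally finite Euclidean buildings, and by Daskalopoulos--Mese \cite{DM} for the Weil--Petersson completion of Teichm\"uller space. Their method is to show that the singular set is small enough for the Bochner formula to be integrated. Theorem~\ref{thm_SS} covers the second case without this regularity theory. We do not address whether every building has property \M. Theorem~\ref{thm_C0} is an analogue of Gromov's $C^0$ theorem for lower scalar curvature bounds \cite{Gro14}. Among our tools, smoothing by centers of mass goes back to Karcher \cite{Kar}, and the degeneration of long necks to geodesics is familiar from work such as \cite{CT}.

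Section~\ref{sec_form} collects the properties of the energy form. Section~\ref{sec_smooth} proves the equivalence of (a), (b), (c), and Theorem~\ref{thm_C0}. Sections~\ref{sec_ultra} and~\ref{sec_SS} prove Theorems~\ref{thm_limit} and~\ref{thm_SS}. Section~\ref{sec_node} studies the opening of a node, which gives the equivalence with (d) and Theorem~\ref{thm_converse}.

\section*{Notations}
\begin{itemize}
\item We write $dd^c=i\p\bar\p$. On $\C^2$ we put $dV=(i\,dz_1\wedge d\bar z_1)\wedge(i\,dz_2\wedge d\bar z_2)$.
\item For a map $f$ from a Riemann surface, $E(f)=\int T_f=\frac12\int|df|^2$.
\item For $y,y'\in Y$, the point $(1-\tau)y+\tau y'$ lies on the geodesic from $y$ to $y'$ at the fraction $\tau$ of its length.
\item $\B_r$ is the closed ball of radius $r$ about the origin. Subscripts on a smooth map denote partial derivatives when they are coordinates or coordinate indices.
\end{itemize}

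\section{The energy form}\label{sec_form}

In this section we recall what we need about maps to $\CAT$ spaces, and then compute $dd^cT_u$ for a smooth target.

\subsection{Maps to $\CAT$ spaces}
Convexity of the distance shows that $w=(1-\tau)u+\tau v$, where $\tau$ is a Lipschitz function with values in $[0,1]$, satisfies
\begin{equation}\label{eq_interp}
\sqrt{h_w(\xi,\xi)}\le(1-\tau)\sqrt{h_u(\xi,\xi)}+\tau\sqrt{h_v(\xi,\xi)}+|d\tau(\xi)|\,d(u,v).
\end{equation}
The nearest point projection onto a closed convex subset is $1$-Lipschitz, so it does not increase $h_u$. Compactly supported probability measures on $Y$ have barycenters, and by \cite{Stu}
\begin{equation}\label{eq_bar}
d(\operatorname{bar}\mu,\operatorname{bar}\nu)\le W_1(\mu,\nu)=\sup\Bigl\{\int F\,d\mu-\int F\,d\nu:\ F\text{ is $1$-Lipschitz}\Bigr\}.
\end{equation}

We use the following results of Korevaar--Schoen \cite{KS}, for a smooth Riemannian domain. The energy, also with a continuous nonnegative weight, is lower semicontinuous under $L^2$ convergence. The Dirichlet problem has a minimizer in $W^{1,2}$, and minimizers are locally Lipschitz in the interior. These results apply to $E_\Omega$, because a strictly positive $(n-1,n-1)$-form is the $(n-1)$-st power of a Hermitian metric. Infima of energy will be taken over locally Lipschitz maps.

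\begin{lemma}\label{lem_dirichlet}
Let $\alpha:\B\to Y$ be Lipschitz with values in a closed convex set $Q$. Then $E_{\Omega'}$ has a minimizer $u$ with the boundary values of $\alpha$ and with values in $Q$. It satisfies $\E_\Omega(\alpha)\le E_\Omega(u)$ for every $\Omega$, with equality for $\Omega=\Omega'$. If $Q$ lies in the smooth part of $Y$, then $u$ is smooth in the interior of $\B$.
\end{lemma}

\begin{proof}
Project a $W^{1,2}$ minimizer onto $Q$ to obtain $u$. Interpolate from $u$ to $\alpha$ in the shell $1-2\varepsilon\le|x|\le1-\varepsilon$, and use $\alpha$ outside it. This gives a Lipschitz competitor. The function $d(u,\alpha)$ belongs to $W^{1,2}_0$. By \eqref{eq_interp} and the Poincar\'e inequality, the energy of the competitor on $\B\setminus\B_{1-2\varepsilon}$ is at most
\[
C\int_{\B\setminus\B_{1-2\varepsilon}}\bigl(\operatorname{tr}h_u+\operatorname{tr}h_\alpha+|\nabla d(u,\alpha)|^2\bigr),
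\]
which tends to zero. This proves the inequality, and equality for $\Omega'$ follows from minimality. Finally, a locally Lipschitz weak solution of the harmonic map equation is smooth.
\end{proof}

\subsection{The Bochner formula}
Let $u$ be a smooth map from a complex manifold to a Riemannian manifold $N$. Its complex Hessian
\[
\beta=i\sum\beta_{j\bar k}\,dz_j\wedge d\bar z_k,\qquad\beta_{j\bar k}=\nabla_ju_{\bar k},
\]
is a real $(1,1)$-form with values in $u^*TN$. Since $\Omega$ is closed, the Euler--Lagrange equation of $E_\Omega$ is $\beta\wedge\Omega=0$.

\begin{lemma}[Siu, Sampson]\label{lem_bochner}
In complex dimension two,
\begin{equation}\label{eq_bochner}
dd^cT_u=2\bigl(|\beta_{1\bar2}|^2-\langle\beta_{1\bar1},\beta_{2\bar2}\rangle-\K(u_1,u_2)\bigr)\,dV .
\end{equation}
In any dimension $n\ge2$, let $\omega$ be a K\"ahler form and $\gamma$ a product of $n-2$ K\"ahler forms. If $\KC\le0$ and $\beta\wedge\omega\wedge\gamma=0$, then $dd^cT_u\wedge\gamma\ge0$.
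\end{lemma}

\begin{proof}
Write $D'+D''$ for the pulled-back connection. It is torsion free, so $D''\bar\p u=0$ and $D''\p u=-D'\bar\p u$. Moreover $\beta=iD'\bar\p u$. Differentiating $T_u=i\langle\p u\wedge\bar\p u\rangle$ twice gives
\[
dd^cT_u=-\langle\beta\wedge\beta\rangle+\mathcal R,\qquad\mathcal R=\langle(D')^2\bar\p u\wedge\bar\p u\rangle .
\]
On the complex plane spanned by $\p_1,\p_2$, the form $\mathcal R$ restricts to $-2\K(u_1,u_2)\,dV$. This gives \eqref{eq_bochner}.

If $\KC\le0$, it follows that $\mathcal R$ is nonnegative on every complex $2$-plane. As $\gamma$ is a sum of products of forms $i\lambda\wedge\bar\lambda$, we get $\mathcal R\wedge\gamma\ge0$. Alexandrov's inequality for mixed discriminants states that a real $(1,1)$-form $b$ with $b\wedge\omega\wedge\gamma=0$ satisfies $b\wedge b\wedge\gamma\le0$; see \cite{Tim}. Apply this to the components of $\beta$ in an orthonormal frame.
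\end{proof}

The next lemma supplies maps for which the curvature term dominates.

\begin{lemma}\label{lem_small}
Let $\ell:\C^n\to T_pN$ be real linear. For small $r>0$ there is a smooth map $u:\B\to N$, harmonic for the flat metric, such that $u(0)=p$ and $u=r\ell+O(r^3)$ in $C^2$, in normal coordinates at $p$. If $n=2$ and $\ell=2\operatorname{Re}(z_1Z+z_2W)$, then
\begin{equation}\label{eq_small}
dd^cT_u=\bigl(-2r^4\K(Z,W)+O(r^5)\bigr)\,dV .
\end{equation}
\end{lemma}

\begin{proof}
For $u=rv$ the equation is $\Delta v+r\Gamma(rv)(dv,dv)=0$. The second term is $O(r^2)$, since the Christoffel symbols $\Gamma$ vanish at $p$. The Laplacian is an isomorphism onto $C^{0,1/2}$ from the space of $C^{2,1/2}$ maps that vanish at $0$ and are constant on $\p\B$. The implicit function theorem gives a solution with $v-\ell=O(r^2)$ in this space, and it is smooth by Schauder theory. Then $\beta=O(r^3)$, and \eqref{eq_small} follows from \eqref{eq_bochner}.
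\end{proof}

\section{Riemannian targets}\label{sec_smooth}

In this section we compare property \M\ with the curvature tensor, and then treat uniform limits of metrics.

\subsection{Monotonicity and curvature}

\begin{proposition}\label{prop_smooth}
Let $Y$ be a complete $\CAT$ space.
\begin{enumerate}
\item If a closed convex set $Q$ lies in the smooth part of $Y$ and $\KC\le0$ along $Q$, then $Q$ has property \M.
\item If \eqref{eq_M} holds in $Y$ for $n=2$, then $\KC\le0$ on the smooth part of $Y$.
\end{enumerate}
In particular, conditions \textup{(a), (b), (c)} of Theorem~\ref{thm_char} are equivalent.
\end{proposition}

\begin{proof}
(1) Put $\Omega=\omega\wedge\gamma$ and $\Omega'=(\omega+dd^c\psi)\wedge\gamma$. Let $u$ be the minimizer of $E_{\Omega'}$ from Lemma~\ref{lem_dirichlet}. Integration by parts and Lemma~\ref{lem_bochner} give
\[
\E_\Omega(\alpha)\le E_\Omega(u)=E_{\Omega'}(u)-\int\psi\,dd^cT_u\wedge\gamma\le E_{\Omega'}(u)=\E_{\Omega'}(\alpha).
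\]

(2) Let $\omega$ be the flat form, and let $u$ be as in \eqref{eq_small}, with image inside a small ball in the smooth part. This ball is convex, and the energy is convex along geodesic interpolations by \eqref{eq_interp}. Hence the critical point $u$ minimizes $E_\omega$ among maps into the ball, and by projection among maps into $Y$. For a small nonzero test function $\psi\ge0$ we obtain
\[
E_\omega(u)=\E_\omega(u)\le\E_{\omega+dd^c\psi}(u)\le E_\omega(u)+\int\psi\,dd^cT_u .
\]
Letting $r\to0$ in \eqref{eq_small} gives $\K(Z,W)\le0$.
\end{proof}

\subsection{Uniform limits of metrics}

\begin{proof}[Proof of Theorem~\ref{thm_C0}]
If $\kappa>0$, consider the cone metric $ds^2+s^2\kappa g$. Its curvature is
\[
\K^{\mathrm{cone}}(Z,W)=s^2\kappa\bigl(\K(Z',W')-\kappa|Z'\wedge W'|^2\bigr),
\]
where $Z',W'$ are the components tangent to $N$. Thus $g$ has $\KC\le\kappa$ exactly when its cone has $\KC\le0$. The cone metrics also converge locally uniformly, so we may assume $\kappa\le0$.

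\textbf{Step 1: comparison maps.} Fix $p$ and $Z,W\in T_pN\otimes\C$. Let $V$ be the closed $g$-ball of radius $4\delta$ about $p$. If $\delta$ is small, a smooth $g$-harmonic map $\B\to V$ is the unique energy minimizer among $W^{1,2}$ maps into $V$ with the same boundary values \cite{HKW,JK}. Let $u$ be as in \eqref{eq_small} for the metric $g$, with $r$ so small that its Lipschitz constant is less than $\delta/2$.

For large $k$, the $g_k$-exponential map at $p$ sends the tangent ball of radius $3\delta$ into $V$. It is a local diffeomorphism, because $g_k$ has nonpositive sectional curvature. With the pulled-back metric, the closed tangent ball of radius $2\delta$ is simply connected and nonpositively curved, with convex boundary. It is therefore $\CAT$. By the Gauss lemma, paths from $p$ of length less than $\delta$ lift to the tangent ball of radius $\delta$. Lifting along the radii of $\B$, we lift $u$ to that ball.

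Apply Lemma~\ref{lem_dirichlet} to the lift and project back to $N$. We get maps $v^k:\B\to V$ with the boundary values of $u$, smooth and $g_k$-harmonic in the interior, whose $g_k$-energy is at most that of $u$.

\textbf{Step 2: passage to the limit.} Since $g_k\to g$ uniformly on $V$, the $v^k$ form a minimizing sequence for the $g$-energy. By uniqueness they converge weakly to $u$. The energies converge as well, so the convergence is strong in $W^{1,2}$. After passing to a subsequence, $v^k$ and $dv^k$ converge almost everywhere.

For $v^k$ we have $\beta_{2\bar2}=-\beta_{1\bar1}$. For a test function $\psi\ge0$, formula \eqref{eq_bochner} gives
\[
\int T_{v^k}\wedge dd^c\psi\ \ge\ -2\kappa\int\psi\,|v^k_1\wedge v^k_2|^2\,dV,
\]
where both sides are computed with $g_k$. The left side converges, and Fatou's lemma applies to the right side because $\kappa\le0$. So the same inequality holds for $u$ and $g$. Divide by $r^4$ and let $r\to0$. By \eqref{eq_small} we find $\K(Z,W)\le\kappa|Z\wedge W|^2$.
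\end{proof}

\section{Ultralimits}\label{sec_ultra}

In this section we move maps back and forth between an ultralimit and the spaces that approximate it, with a small loss of energy.

\subsection{Mollification}
Let $\eta_\delta$ be a standard mollifier on $\R^{2n}$ supported in $\B_\delta$. For a measurable map $w:\R^{2n}\to Y$ with relatively compact image, let $S_\delta w(x)$ be the barycenter of the image of $\eta_\delta(x-y)\,dy$ under $w$.

If $H$ is a continuous field of nonnegative quadratic forms, we say that $H$ {\it controls} $w$ if
\[
d\bigl(w(x),w(x+\xi)\bigr)\le\int_0^1\sqrt{H_{x+s\xi}(\xi,\xi)}\,ds\qquad\text{for all }x,\xi .
\]
This implies $h_w\le H$ almost everywhere. If $w$ is Lipschitz, then Fubini's theorem and Jensen's inequality give
\begin{equation}\label{eq_moll}
\int\eta_\delta(y)\,d\bigl(w(x-y),w(x+\xi-y)\bigr)\,dy\le\int_0^1\sqrt{(\eta_\delta*h_w)_{x+s\xi}(\xi,\xi)}\,ds .
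\end{equation}
By \eqref{eq_bar}, it follows that $\eta_\delta*h_w$ controls $S_\delta w$.

\subsection{Stability of the monotonicity property}

\begin{proof}[Proof of Theorem~\ref{thm_limit}]
The energy is homogeneous under rescaling and additive in products, and it does not increase under projection to a convex set. The last assertion is Proposition~\ref{prop_smooth}(2).

It remains to treat an ultralimit $Y$ of pointed spaces $Y_k$ with property \M. It is a complete $\CAT$ space \cite{BH}. Put $\Omega=\omega\wedge\gamma$ and $\Omega'=(\omega+dd^c\psi)\wedge\gamma$, and let $u:\B\to Y$ be Lipschitz. For small $\delta$ we construct a Lipschitz map $v$, equal to $u$ on $\p\B$, with
\begin{equation}\label{eq_goal}
E_\Omega(v)\le E_{\Omega'}(u)+o(1)\qquad(\delta\to0).
\end{equation}
This implies \eqref{eq_M}. Write $T_w\wedge\Omega=\langle a,h_w\rangle\,dx$, where $a$ is a smooth positive definite matrix. Extend $u$ and $a$ to $\R^{2n}$ so that they are radially constant outside $\B$. Below, $C$ is independent of $k$ and $\delta$, and statements about $k$ are meant along the ultrafilter.

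\textbf{Step 1: lifting $u$.} Choose a measurable map $\bar u$ with finitely many values and $d(\bar u,u)\le\delta^2$. Representing each value by a sequence, we obtain maps $\bar u^k$ to $Y_k$ with
\begin{equation}\label{eq_lift}
d\bigl(\bar u^k(y),\bar u^k(y')\bigr)\le d\bigl(u(y),u(y')\bigr)+3\delta^2 .
\end{equation}
Set $u^k=S_\delta\bar u^k$. For a $1$-Lipschitz function $F$ on $Y_k$, put
\[
G(y)=\inf_{y'}\bigl\{F(\bar u^k(y'))+d(u(y),u(y'))\bigr\}.
\]
Then $|G(y)-G(y')|\le d(u(y),u(y'))$, and $|G-F\circ\bar u^k|\le3\delta^2$ by \eqref{eq_lift}. Also, translating $\eta_\delta$ by $\xi$ changes it by at most $C|\xi|/\delta$ in $L^1$. Therefore \eqref{eq_bar} and \eqref{eq_moll} give
\[
d\bigl(u^k(x),u^k(x+\xi)\bigr)\le\int_0^1\sqrt{(\eta_\delta*h_u)_{x+s\xi}(\xi,\xi)}\,ds+C\delta|\xi| .
\]
Thus $u^k$ is $C$-Lipschitz, and $E_{\Omega'}(u^k)\le E_{\Omega'}(u)+o(1)$ uniformly in $k$. Moreover $d(u^k,\bar u^k)\le C\delta$, so the ultralimit of the $u^k$ is within $C\delta$ of $u$.

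\textbf{Step 2: applying property \M.} There is a Lipschitz map $v^k$, equal to $u^k$ outside the interior of $\B$, with $E_\Omega(v^k)\le E_{\Omega'}(u^k)+\delta$. In particular $\int_{\B_2}\operatorname{tr}h_{v^k}\le C$. The map $w^k=S_\delta v^k$ is controlled by $H^k=\eta_\delta*h_{v^k}$. Outside $\B_{1+\delta}$ we have $|H^k|\le C$ and $d(w^k,u^k)\le C\delta$. Since $a$ is Lipschitz,
\[
\int_{\B_{1+\delta}}\langle a,H^k\rangle\le\int_{\B_{1+2\delta}}\langle a,h_{v^k}\rangle+C\delta\le E_\Omega(v^k)+C\delta .
\]
For fixed $\delta$ the $H^k$ are bounded in $C^1$, so they converge locally uniformly along the ultrafilter to a field $H$. The $w^k$ are uniformly Lipschitz, and their ultralimit $w$ is controlled by $H$. Consequently
\[
\int_{\B_{1+\delta}}\langle a,h_w\rangle\le E_{\Omega'}(u)+o(1),
\]
while $|h_w|\le C$ and $d(w,u)\le C\delta$ outside $\B_{1+\delta}$.

\textbf{Step 3: restoring the boundary values.} Interpolate from $w$ to $u$ across $\B_{1+2\delta}\setminus\B_{1+\delta}$. By \eqref{eq_interp}, this shell contributes $O(\delta)$ to the energy. Compose the result with $x\mapsto(1+2\delta)x$, which changes the energy by $O(\delta)$. The resulting map $v:\B\to Y$ equals $u$ on $\p\B$ and satisfies \eqref{eq_goal}.
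\end{proof}

\begin{example}\label{ex}
Symmetric spaces of noncompact type have $\KC\le0$ \cite{Sam}. Hence all closed convex subsets of their ultralimits have property \M.

The Weil--Petersson metric on Teichm\"uller space has nonpositive curvature operator \cite{Wu}, hence $\KC\le0$. It is exhausted by compact convex sets \cite{Wol}, which have property \M\ by Proposition~\ref{prop_smooth}. The completion is a closed convex subset of their ultralimit. So the completion and all its asymptotic cones have property \M.
\end{example}

\section{Pluriharmonicity and plurisubharmonicity}\label{sec_SS}

In this section $Y$ has property \M. We first extend \eqref{eq_M} from balls to manifolds, and then derive both parts of Theorem~\ref{thm_SS}.

\begin{lemma}\label{lem_global}
Let $X$ be a compact complex manifold of dimension $n\ge2$, possibly with boundary, and let $\pi_1(X)$ act isometrically on $Y$. Let $\varphi\ge0$ be smooth and vanish near $\p X$. Suppose that $\omega$ and $\omega'=\omega+dd^c\varphi$ are K\"ahler, and let $\gamma$ be a product of $n-2$ K\"ahler forms. Then
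\[
\inf E_{\omega\wedge\gamma}\le\inf E_{\omega'\wedge\gamma},
\]
where both infima are over equivariant locally Lipschitz maps.
\end{lemma}

\begin{proof}
Use a partition of unity to write $\varphi=\sum_{a=1}^A\varphi_a$, where each $\varphi_a\ge0$ is supported inside a coordinate ball. Starting from $\omega$, add $dd^c\varphi_1/J,\dots,dd^c\varphi_A/J$ in turn, and repeat this $J$ times. Every intermediate form is within $O(1/J)$ of the segment from $\omega$ to $\omega'$, so it is K\"ahler for large $J$. Two consecutive forms differ as in Definition~\ref{def_M}. A map can be changed on one ball and its translates without losing equivariance. Hence the infimum does not decrease at any step.
\end{proof}

\subsection{Compact K\"ahler manifolds}

\begin{proof}[Proof of Theorem~\ref{thm_SS}(1)]
We may assume that $n=\dim X\ge2$.

\textbf{Step 1: changing the metric in its class.} Let $\omega,\omega'$ be cohomologous K\"ahler forms. By the $\p\bar\p$-lemma, $\omega'=\omega+dd^c\varphi$, and we may add a constant to make $\varphi\ge0$. Lemma~\ref{lem_global}, applied in both directions, gives
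\[
\inf E_{\omega\wedge\gamma}=\inf E_{\omega'\wedge\gamma}.
\]
Suppose that $u$ attains the first infimum. The function $s\mapsto E_{(\omega+s(\omega'-\omega))\wedge\gamma}(u)$ is affine and has a local minimum at $s=0$. It is therefore constant, and $u$ attains the second infimum too.

Now replace the factors of $\omega^{n-1}$ by $\omega'$ one at a time. We conclude that the least energy depends only on the class. We also conclude that a map $u$ harmonic for $\omega$ minimizes the energy for every cohomologous $\omega'$.

\textbf{Step 2: arbitrary flat metrics near a point.} Take coordinates $z=(z_1,z')$ in which a given germ of a smooth curve is $\{z'=0\}$. Write $\omega=dd^c\phi$ in this chart. Let $\lambda$ be a small positive multiple of $\log|z|$, cut off away from the origin, so that $\omega+dd^c\lambda>0$ on $X\setminus\{0\}$. Choose $0<r_1<r_0$ and $m$ such that $\phi+\lambda\ge m$ near $\{|z|=r_0\}$ and $\phi+\lambda\le m-5$ on $\{|z|\le r_1\}$.

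Let $q$ be a positive Hermitian quadratic form with $q\le1$ near $\{|z|\le r_0\}$. On this ball, replace $\phi+\lambda$ by the regularized maximum of $\phi+\lambda$ and $q+m-3$. This produces a smooth K\"ahler form, cohomologous to $\omega$, which equals $dd^cq$ on $\{|z|<r_1\}$. The radius $r_1$ does not depend on $q$.

Take $q$ proportional to $\varepsilon|z_1|^2+|z'|^2$, and fix a polydisc $D\times D'\subset\{|z|<r_1\}$. By Step 1, $u$ minimizes
\[
\int_{D\times D'}\Bigl(h_u(\p_1,\p_{\bar1})+\varepsilon\sum_{j\ge2}h_u(\p_j,\p_{\bar j})\Bigr)
\]
under compactly supported Lipschitz changes. Let $\varepsilon\to0$ and write $u^{z'}=u(\cdot,z')$. Then $u$ minimizes $\int_{D'}E(u^{z'})$ under such changes.

\textbf{Step 3: a single slice.} Suppose that a Lipschitz map $v:D\to Y$ agrees with $u^0$ outside a compact set and has smaller energy. Choose a cutoff function $\zeta$ on $D$ that equals $1$ near this set. Then $\int\zeta T_v<\int\zeta T_{u^0}$. For a nonzero cutoff function $\chi$ on $D'$, put $w=(1-\chi\zeta)u+\chi\zeta v$. On the support of $d\zeta$ we have $d(u^{z'},v)=O(|z'|)$. Hence \eqref{eq_interp} gives
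\[
E(w^{z'})-E(u^{z'})\le\chi(z')\Bigl(\int\zeta T_v-\int\zeta T_{u^{z'}}+O(|z'|)\Bigr).
\]
By lower semicontinuity, the bracket is negative for $z'$ near $0$. If $\chi$ is supported there, this contradicts Step 2.

So $u^0$ minimizes the energy under compactly supported Lipschitz changes. By the cutoff argument in Lemma~\ref{lem_dirichlet}, it is also a $W^{1,2}$ minimizer on each smaller disc.
\end{proof}

\subsection{Families of closed surfaces}

\begin{proof}[Proof of Theorem~\ref{thm_SS}(2)]
Let $\pi:X\to\Delta$ be the universal curve over a closed holomorphic disc in Teichm\"uller space, and let $\omega$ be a K\"ahler form on $X$. Write $e(t)$ for the infimum of the energy on the fiber $X_t$. In a smooth trivialization, the energies for nearby fibers differ by a factor close to $1$. So $e$ is continuous, and an almost minimizing map for one fiber is almost minimizing for nearby fibers.

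Fix $\delta>0$. Take the barycenter of finitely many such maps, with weights given by a partition of unity on $\Delta$. By \eqref{eq_bar}, this is an equivariant locally Lipschitz map $u$ on $\widetilde X$ with $E(u|_{X_t})\le e(t)+\delta$ for all $t$.

Let $\psi\ge0$ be a test function on $\Delta$. Choose an area form $\sigma$ such that $\sigma'=\sigma+dd^c\psi>0$. Apply Lemma~\ref{lem_global} to the K\"ahler form $\pi^*\sigma+\varepsilon\omega$ and the function $\pi^*\psi$. We get
\[
\int_\Delta e\,\sigma\le\inf E_{\pi^*\sigma+\varepsilon\omega}\le E_{\pi^*\sigma'+\varepsilon\omega}(u)\le\int_\Delta(e+\delta)\,\sigma'+\varepsilon E_\omega(u).
\]
Let $\varepsilon\to0$ and then $\delta\to0$. This gives $\int e\,dd^c\psi\ge0$, so $e$ is subharmonic.
\end{proof}

\section{Detecting curvature by surfaces}\label{sec_node}

In this section we join two harmonic surfaces through a point $p$ by a neck $zw=t$. The complex sectional curvature at $p$ appears in the Laplacian of the energy of a comparison map, with the large factor $\log(1/|t|)$. We then construct enough closed harmonic surfaces through $p$.

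\subsection{Opening a node}

\begin{lemma}\label{lem_fiber}
Let $\pi:X\to\Delta$ be a holomorphic family of compact Riemann surfaces, which is a product near the boundary of the fibers if there is one. Let $U:X\to N$ be smooth, with boundary values independent of $t\in\Delta$. Then $F(t)=E(U|_{X_t})$ satisfies $dd^cF=\pi_*dd^cT_U$.
\end{lemma}

\begin{proof}
Fiber integration commutes with $dd^c$ on forms that vanish near the boundary. It therefore suffices to consider $\chi T_U$, where $\chi=\chi(z)$ is supported in a product collar. In coordinates $(z,t)$, and with $h=h_U$,
\[
dd^c(\chi T_U)=\bigl(\p_t\p_{\bar t}(\chi h_{z\bar z})+\p_z\p_{\bar z}(\chi h_{t\bar t})-2\operatorname{Re}\p_{\bar z}\p_t(\chi h_{z\bar t})\bigr)\,dV .
\]
Since $U_t=0$ on the boundary, $h_{t\bar t}$ vanishes there to second order, and $\p_th_{z\bar t}$ vanishes there too. By Stokes' theorem the last two terms integrate to zero on each fiber.
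\end{proof}

We consider two situations together. In the first, $N$ is a Hadamard manifold and $\Sigma_1,\Sigma_2$ are closed unit discs with coordinates $z,w$. In the second, $N$ is closed and negatively curved, and $\Sigma_1,\Sigma_2$ are closed Riemann surfaces with coordinate discs $\{|z|\le1\}$ and $\{|w|\le1\}$. In both, let $f^j:\Sigma_j\to N$ be smooth harmonic maps with $f^1(0)=f^2(0)=p$. They minimize the energy for their boundary values or in their homotopy classes.

Form $X_t$ by removing $\{|z|<|t|\}$ and $\{|w|<|t|\}$ and identifying the remaining annuli by $zw=t$. Let $e(t)$ be the least energy on $X_t$, with the given boundary values or in the homotopy class of the connected sum.

\begin{proposition}\label{prop_node}
If $\K(f^1_z(0),f^2_w(0))>0$, then $e$ is not subharmonic on any punctured neighborhood of $0$.
\end{proposition}

\begin{proof}
Put $e_0=E(f^1)+E(f^2)$.

\textbf{Step 1: a lower bound.} An almost minimizing map $f$ on $X_t$ has bounded energy as $t\to0$, by Step 2 below. Hence some circle in the neck satisfies $\int|f_\theta|^2\,d\theta\le C/\log(1/|t|)$. Its image is null-homotopic. Cut along this circle and fill both holes by geodesic cones in the universal cover. The cones have energy $o(1)$. Since $N$ is aspherical, we obtain competitors for $f^1$ and $f^2$. Thus $e(t)\ge e_0-o(1)$.

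\textbf{Step 2: an upper bound.} On the coordinate discs write $f^j=\exp_p\hat f^j$ with $\hat f^j(0)=0$. Let $\chi$ be a smooth function on $\C$ that equals $1$ on $\{|z|\le1/3\}$ and $0$ on $\{|z|\ge1/2\}$. Set
\[
U(z,w)=\exp_p\bigl(\chi(w)\hat f^1(z)+\chi(z)\hat f^2(w)\bigr).
\]
For $|t|<1/6$, its restriction to $zw=t$ equals $f^1(z)$ where $|z|\ge1/2$ and $f^2(w)$ where $|w|\ge1/2$. So it extends to a competitor on $X_t$, and its energy $F(t)$ satisfies $e\le F$. The part of the curve $zw=t$ with $|z|,|w|\le\varepsilon$ has area $O(\varepsilon^2)$. It follows that $F(t)\to e_0$ as $t\to0$.

Write $dd^cT_U=\varrho\,dV$. The complex Hessian of $U$ vanishes at the origin, because the $f^j$ are harmonic and the Christoffel symbols vanish at $p$. By \eqref{eq_bochner},
\[
\varrho(0,0)=-2\K(f^1_z(0),f^2_w(0))<0 .
\]
Since $\varrho(z,w)=\varrho(0,0)+O(|z|+|w|)$, Lemma~\ref{lem_fiber} gives
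\[
\p_t\p_{\bar t}F=\int_{|t|\le|z|\le1}\varrho(z,t/z)\,\frac{i\,dz\wedge d\bar z}{|z|^2}=4\pi\varrho(0,0)\log\frac1{|t|}+O(1).
\]
Thus $F$ is strictly superharmonic on a small punctured disc.

\textbf{Step 3: the maximum principle.} If $e$ were subharmonic, then $e-F$ would be a nonpositive, strictly subharmonic function on a punctured disc. By Steps 1 and 2 it tends to $0$ at the origin. It would extend to a nonconstant subharmonic function with an interior maximum, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_char}]
By Proposition~\ref{prop_smooth}, it remains to compare (a) and (d).

Assume (a). The Dirichlet problem on the annulus has a unique solution, smooth up to the boundary \cite{Ham}. Its Jacobi operator is positive, so the solution depends smoothly on $t$. The resulting map $U$ on the total space has $\beta_{z\bar z}=0$ in coordinates $(z,t)$. Hence $dd^cT_U\ge0$ by \eqref{eq_bochner}, and $\mathcal A$ is subharmonic by Lemma~\ref{lem_fiber}.

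If (a) fails, choose $Z,W$ at $p$ with $\K(Z,W)>0$. Lemma~\ref{lem_small} gives harmonic discs centered at $p$ with $f^1_z(0)=rZ+O(r^3)$ and $f^2_w(0)=rW+O(r^3)$. For their boundary loops, $\mathcal A=e$. For small $r$, Proposition~\ref{prop_node} shows that (d) fails.
\end{proof}

\subsection{Closed harmonic surfaces with a prescribed tangent line}

\begin{proposition}\label{prop_jets}
Let $N$ be closed and negatively curved, of dimension at least two, and let $p\in N$. Consider harmonic maps $f$ from closed Riemann surfaces of genus at least two, together with a local coordinate $z$ such that $f(0)=p$. The positive multiples of the vectors $f_z(0)$ are dense in $T_pN\otimes\C$.
\end{proposition}

\begin{proof}
We work in the universal cover $\widetilde N$ and write $p$ also for a lift. We construct surfaces that collapse to a wedge of geodesic loops at $p$.

\textbf{Step 1: balanced loops.} For a deck transformation $g$, the function $D_g(x)=d(x,gx)^2$ is convex, with
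\[
\nabla D_g(x)=-2\bigl(\exp_x^{-1}(gx)+\exp_x^{-1}(g^{-1}x)\bigr).
\]
The pairs of endpoints of axes are dense in $\p\widetilde N\times\p\widetilde N$ \cite{Bal}. Take high powers of elements whose two endpoints are near a given ideal point. This shows that the directions of the vectors $\nabla D_g(p)$ are dense in the unit sphere. So we can choose nontrivial $g_1,\dots,g_m$ such that $0$ is interior to the convex hull of the $\nabla D_j(p)$, where $D_j=D_{g_j}$.

For $q$ in a small closed ball $Q$ about $p$, the vectors $\nabla D_j(q)$ span the tangent space, and there are continuous weights $c_j(q)>0$ with $\sum c_j(q)\nabla D_j(q)=0$. Thus $q$ minimizes
\[
\Phi_q=\sum_jc_j(q)D_j .
\]
It is the only minimizer. Indeed, on a segment of minimizers issuing from $q$, each $D_j$ would be affine. Since $\sqrt{D_j}$ is convex, $D_j$ would be constant there, and the gradients could not span. As $\Phi_q$ is convex, every minimizing sequence converges to $q$. Put
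\[
v_j^\pm(q)=c_j(q)\exp_q^{-1}(g_j^{\pm1}q).
\]

\textbf{Step 2: the surfaces.} Fix $2m$ distinct nonzero points $z_j^\pm\in\C$. Remove small disjoint discs about them from the Riemann sphere, leaving a compact surface $P$ that contains $0$. For large $L$, join the two boundary circles with index $j$ by a flat cylinder $(\R/2\pi\mathbb Z)\times[0,\ell_j]$, where $\ell_j=L/c_j(q)$. We glue by the coordinates $-\log(z-z_j^\pm)$, and give $P$ a fixed conformal metric that matches the cylinders. The result is a closed surface of genus $m\ge3$.

Consider the representation that is trivial on $\pi_1(P)$ and sends the $j$-th handle to $g_j$. Its image is not cyclic, since otherwise $\Phi_q$ would be minimal along an axis. Hence there is a unique equivariant harmonic map $f=f^{L,q}$ \cite{ES,Har}. By uniqueness and elliptic estimates, it depends continuously on $q$. We claim that, as $L\to\infty$ and $q_L\to q$, the maps $f=f^{L,q_L}$ satisfy
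\begin{equation}\label{eq_jet}
f(0)\to q,\qquad L\,f_z(0)\to\sum_{j,\pm}\frac{v_j^\pm(q)}{2z_j^\pm}.
\end{equation}

\textbf{Step 3: convergence of the energy.} Compare $f$ with the map that equals $q_L$ on $P$ and follows geodesics on the cylinders. This gives $E(f)\le\pi\Phi_{q_L}(q_L)/L$. The Eells--Sampson inequality $\Delta|df|^2\ge-C|df|^2$ then shows that $\lambda:=\max|df|\to0$.

Put $x=f(0)$. The image of $P$ is within $o(1)$ of $x$. So the energy $E_j$ of the $j$-th cylinder satisfies
\[
E_j\ge\pi\bigl(d(x,g_jx)-o(1)\bigr)^2/\ell_j .
\]
Summing over $j$ gives $\Phi_q(x)\le\Phi_q(q)+o(1)$. Hence $x\to q$, and $LE_j\to\pi c_j(q)D_j(q)$ for each $j$.

\textbf{Step 4: convergence of the derivative.} On the flat cylinders $|df|^2$ is subharmonic, so the maximum $\lambda$ is attained on $P$. In normal coordinates at $q$, a subsequence of $(f-x)/\lambda$ converges in $C^1_{\mathrm{loc}}$ to a nonconstant harmonic map $H$ from the punctured sphere to $T_q\widetilde N$. Its gradient is bounded on the cylindrical ends. Therefore
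\[
H=\mathrm{const}-\sum_{j,\pm}a_j^\pm\log|z-z_j^\pm|,
\]
where the vectors $a_j^\pm$ are not all zero. We may also assume that $L\lambda\to\Lambda\in[0,\infty]$.

Fix one end, write $a=a_j^\pm$ and $v=v_j^\pm(q)$, and let $s$ be the distance along the cylinder from this end. The Hopf differential of $f$ is holomorphic, so $\int(|f_s|^2-|f_\theta|^2)\,d\theta$ is independent of $s$. Divided by $\lambda^2$, it tends to $2\pi|a|^2$. By Step 3 it is at most
\[
2E_j/\ell_j=\bigl(2\pi|v|^2+o(1)\bigr)/L^2 .
\]
Applying this to an end with $a\ne0$ shows that $\Lambda<\infty$. For every end it then gives $|\Lambda a|\le|v|$.

Next, the function $d(f,g_j^{\pm1}q)$ is subharmonic, so its mean $b(s)$ over the circles of the cylinder is convex. We have $b(0)\to d(q,g_jq)$ and $b(\ell_j)\to0$. Hence
\[
L\,b'(0)\le L\,\frac{b(\ell_j)-b(0)}{\ell_j}=-|v|+o(1).
\]
The left side tends to $-\langle\Lambda a,v\rangle/|v|$. Thus $\langle\Lambda a,v\rangle\ge|v|^2$, and together with $|\Lambda a|\le|v|$ this forces $\Lambda a=v$. The limit $\Lambda H_z(0)$ is therefore the same for all subsequences, which proves \eqref{eq_jet}.

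\textbf{Step 5: passing through $p$.} By \eqref{eq_jet}, the continuous maps $q\mapsto f^{L,q}(0)$ converge uniformly to the identity on $Q$. For large $L$, Brouwer's theorem gives $q_L$ with $f^{L,q_L}(0)=p$, and necessarily $q_L\to p$. So $\sum v_j^\pm(p)/(2z_j^\pm)$ lies in the closure of the set in the statement. The $v_j^\pm(p)$ span $T_pN$, and the $z_j^\pm$ are arbitrary distinct nonzero numbers. These sums are therefore dense in $T_pN\otimes\C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_converse}]
If $\KC\le0$, the energy is plurisubharmonic by \cite{Tol}, or by Theorems~\ref{thm_char} and~\ref{thm_SS}(2).

Suppose that $\K(Z,W)>0$ at some point $p$. This condition is open and is unchanged by rescaling $Z$ and $W$. By Proposition~\ref{prop_jets}, there are closed harmonic surfaces $f^1,f^2$ through $p$ with $\K(f^1_z(0),f^2_w(0))>0$. The family $X_t$ lifts locally to a holomorphic map into Teichm\"uller space. If the least energy in the class of the connected sum were plurisubharmonic, then $e$ would be subharmonic on a punctured disc. This contradicts Proposition~\ref{prop_node}.
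\end{proof}

\end{document}
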